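\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Monodromy substitutions]{Monodromy substitutions and factorization semigroups of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a surface of genus $g\geq 3$ with one boundary component. We prove that there is a fixed positive factorization $\Theta$ of a power of the boundary twist with the following property. For any two positive factorizations $u$ and $v$ of the same mapping class, $u\Theta$ and $v\Theta$ are related by Hurwitz moves, lantern substitutions and chain substitutions. Without the extra factor, no family of substitutions of bounded length is sufficient. As an application, the stabilization in Auroux's classification of Lefschetz fibrations with irreducible fibres can be performed by a fibre sum with one fibration having a section of square $-K$, where $K$ depends only on $g$.
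\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a compact connected oriented surface of genus $g\geq 3$ with one boundary component, and let $G$ be its mapping class group relative to the boundary. Denote by $t_c$ the right-handed Dehn twist about a curve $c$, and by $\tau$ the boundary twist. Mapping classes are composed from right to left.

The {\it factorization semigroup} $\F$ (see \cite{KK}) is the semigroup with identity generated by letters $x_c$, one for each isotopy class of nonseparating curves, subject to the {\it Hurwitz relations} $x_ax_b=x_{t_a(b)}x_a$. Let $\pi:\F\to G$ be the homomorphism $x_c\mapsto t_c$. The group $G$ acts on $\F$ by ${}^fx_c=x_{f(c)}$, and for all $u,v\in\F$ we have
\begin{equation}\label{hur}
u\,v={}^{\pi(u)}v\;u .
\end{equation}
An element $u\in\F$ describes a Lefschetz fibration over the disc. Its total space is a Stein filling of the open book $(S,\pi(u))$ \cite{LP}, \cite{AO}. If $\pi(u)=\tau^m$, then $u$ also describes a Lefschetz fibration over the sphere with irreducible fibres and a section of square $-m$.

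Let $M$ be the quotient of $\F$ by the {\it lantern} and {\it chain} relations
\begin{equation}\label{sub}
x_{a_1}x_{a_2}x_{a_3}x_{a_4}=x_{b_1}x_{b_2}x_{b_3},\qquad
(x_{c_1}x_{c_2}x_{c_3})^4=x_{d_1}x_{d_2},
\end{equation}
taken for all lantern and three-chain configurations of nonseparating curves in $S$. These relations form finitely many $G$-orbits. A {\it substitution} replaces one side of a relation by the other inside a word. For example, the lantern substitution is a rational blowdown along a sphere of square $-4$ \cite{EG}.

The generators and relations of $M$ give a presentation of the group $G$ \cite{W}, \cite{Ge}. So two positive factorizations of one mapping class are always related by Hurwitz moves and substitutions (\ref{sub}) if negative twists are allowed on the way. The intermediate words then no longer describe Lefschetz fibrations. The problem is whether negative twists can be avoided, as they can for the standard generators of the braid group by Garside's embedding theorem \cite{Ga}. The known remedy is to multiply both factorizations by many copies of a central word, the number of copies depending on the pair (\cite{KK}, \cite{A}; see Claim \ref{stable} below). We show that one fixed word serves for all pairs.

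\begin{thm}\label{main}
There is an element $\Theta\in\F$, with $\pi(\Theta)$ a power of $\tau$, such that for all $u,v\in\F$
$$\pi(u)=\pi(v)\quad\text{implies}\quad u\Theta=v\Theta\ \text{ in } M.$$
\end{thm}

\begin{cor}
For each $g\geq3$ there is a genus $g$ Lefschetz fibration $X_\Theta$ over the sphere with the following property. Let $X_1$ and $X_2$ be genus $g$ Lefschetz fibrations over the sphere with irreducible fibres and with sections of equal square. Then their fibre sums with $X_\Theta$ are connected by lantern and chain substitutions, through fibrations with a section of constant square.
\end{cor}

The factor $\Theta$ cannot be omitted, even if (\ref{sub}) is replaced by all relations up to any given length. In the next statement, twists about all homotopically nontrivial curves are allowed.

\begin{thm}\label{neg}
Let $\Sigma$ be a compact connected oriented surface of genus $h$ with $b\geq1$ boundary components, $h+b\geq4$. For each $L\geq1$ there is a mapping class of $\Sigma$ whose positive factorizations all have length $2L$ and form exactly two Hurwitz classes, and no Dehn twist occurs in both classes.
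\end{thm}

No replacement of a proper subword can pass from one of these classes to the other. Hence the monoid of products of right-handed twists on $\Sigma$ (see the survey \cite{EV}) has no presentation on the set of all twists with relations of bounded length. For quasipositive braids, Hurwitz relations were shown to be insufficient in \cite{AKS}, and Guynee \cite{Gu} recently excluded homogeneous presentations with finitely many conjugacy classes of relations.

The geometric input for Theorem \ref{main} is a directed form of the simple connectivity of the arc complex. Fix $p\in\partial S$. A {\it loop} is an element of $\pi_1(S,p)$ that has a simple representative and differs from $1$ and $(\partial S)^{\pm1}$. Choose a hyperbolic metric with geodesic boundary and represent loops by geodesics. Write $\alpha<\beta$ if $\beta$ leaves $p$ to the right of $\alpha$; this is a total order. Let $i(\alpha,\beta)$ be the number of transverse intersections other than $p$. Let $\A$ be the two-dimensional complex whose simplices are the sets of at most three loops with pairwise $i=0$. In particular, $\alpha$ and $\alpha^{-1}$ are adjacent.

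\begin{thm}\label{paths}
$(i)$ If $\alpha<\beta$, then there is an increasing edge path in $\A$ from $\alpha$ to $\beta$. Any two such paths are connected through increasing paths by moves that exchange two sides of a triangle with the third.

$(ii)$ A closed edge path of length $n$ can be contracted to its base point, by triangle moves and removal of backtracks, through paths of length at most $n+1$.
\end{thm}

Increasing sequences of disjoint arcs were constructed in \cite{HKM}, and our proof uses the surgery of \cite{Ha}.

Theorem \ref{main} also has a consequence in which no substitutions appear.

\begin{thm}\label{hurw}
There is a number $K=K(g)$ such that if $us_0=vs_0$ in $\F$ for some $s_0$, then $us=vs$ in $\F$ for some $s$ with $\pi(s)=\tau^K$.
\end{thm}

Consider two genus $g$ Lefschetz fibrations over the sphere with irreducible fibres, equal Euler characteristics, equal signatures, and sections of equal square. Auroux \cite{A} proved that their monodromy factorizations in $G$ become Hurwitz equivalent after multiplication by sufficiently many copies of a universal one. Theorem \ref{hurw} therefore gives

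\begin{cor}
Two such fibrations become isomorphic after a fibre sum with the same Lefschetz fibration having a section of square $-K(g)$.
\end{cor}

Here the number of singular fibres of the summand depends on the pair. We do not decide whether that number can be bounded too.

\section{Proof of Theorem \ref{paths}}

\begin{claim}\label{surg}
Let $\alpha<\beta$ and $i(\alpha,\beta)>0$, and let $x$ be the first interior point of $\beta$ lying on $\alpha$. There is a loop $\gamma$ such that $\alpha<\gamma<\beta$, $i(\gamma,\beta)<i(\alpha,\beta)$, and $i(\gamma,\eta)=0$ for every loop $\eta$ with $i(\eta,\alpha)=0$ that does not meet the interior of $\beta$ before $x$. The same holds with the order reversed.
\end{claim}

\proof Let $\gamma$ follow $\beta$ to $x$, turn left, and follow $\alpha$ or $\alpha^{-1}$ to $p$. This path is simple. Pushing it slightly to its left gives the assertions on intersections.

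Let $\tilde\alpha$ and $\tilde\beta$ be the lifts starting at a point $\tilde p$ of the universal cover. Let $\alpha'$ be the lift of $\alpha$ that crosses $\tilde\beta$ at the point $\tilde x$ over $x$. The lift of $\gamma$ ends at the endpoint $q$ of $\alpha'$ lying to the left of $\tilde\beta$. Since $\alpha'$ does not cross $\tilde\alpha$, either $q$ lies to the right of $\tilde\alpha$ or it is the endpoint of $\tilde\alpha$. In the first case the geodesic $\gamma$ leaves $p$ strictly between $\alpha$ and $\beta$. Then it is neither trivial nor parallel to the boundary, and we are done.

In the second case $\tilde\alpha$, $\tilde\beta$ and $\alpha'$ bound a geodesic triangle $\tilde p\tilde xq$ on the right of $\tilde\alpha$. Its angle at $q$ projects to the angle between the two ends of $\alpha$. So this angle lies on the right of $\alpha$, that is, $\alpha<\alpha^{-1}$. If $\alpha^{-1}<\beta$, then the lift of $\alpha^{-1}$ starting at $\tilde p$ enters the triangle and crosses $\alpha'$. If $\beta<\alpha^{-1}$, then the lift of $\beta$ starting at $q$ enters the triangle and crosses $\tilde\beta$. Both are impossible, since $\alpha$ and $\beta$ are simple. \qed\\

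Fix $\beta$. For $\alpha\leq\beta$ define an increasing path $C(\alpha)$ from $\alpha$ to $\beta$ as follows. It is trivial if $\alpha=\beta$, and it is the edge $[\alpha,\beta]$ if the two loops are adjacent. Otherwise $C(\alpha)=[\alpha,\gamma]C(\gamma)$, where $\gamma$ is given by Claim \ref{surg}.

Write $\sim$ for the equivalence of increasing paths described in $(i)$. It is enough to show that
\begin{equation}\label{comb}
[\alpha,\alpha']\,C(\alpha')\sim C(\alpha)\qquad\text{for adjacent }\alpha<\alpha'\leq\beta .
\end{equation}
We use induction on $i(\alpha,\beta)+i(\alpha',\beta)$. If this sum is zero, at most one triangle move is needed. Otherwise apply Claim \ref{surg} to whichever of $\alpha,\alpha'$ is met first by $\beta$. The loops $\alpha,\alpha',\gamma$ span a simplex.

If the surgered loop is $\alpha'$, then
$$[\alpha,\alpha']C(\alpha')=[\alpha,\alpha'][\alpha',\gamma]C(\gamma)\sim[\alpha,\gamma]C(\gamma)\sim C(\alpha).$$
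If it is $\alpha$, then $C(\alpha)=[\alpha,\gamma]C(\gamma)$. For $\gamma=\alpha'$ this is (\ref{comb}). In the other cases
$$
\begin{array}{ll}
C(\alpha)\sim[\alpha,\gamma][\gamma,\alpha']C(\alpha')\sim[\alpha,\alpha']C(\alpha') & \text{if }\gamma<\alpha',\\[2pt]
C(\alpha)\sim[\alpha,\alpha'][\alpha',\gamma]C(\gamma)\sim[\alpha,\alpha']C(\alpha') & \text{if }\gamma>\alpha'.
\end{array}
$$
This proves $(i)$.

For $(ii)$, let $\beta$ be the base point of the path. Apply Claim \ref{surg} to a vertex $\alpha$ of the path that is crossed first by $\beta$. The new loop $\gamma$ is adjacent or equal to $\alpha$ and to both its neighbours on the path. Thus $\alpha$ can be replaced by $\gamma$ across two possibly degenerate triangles, and the total intersection with $\beta$ decreases. When it reaches zero, the path lies in the star of $\beta$, and its vertices can be removed one at a time. \qed

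\section{Proof of Theorem \ref{main}}

We shall attach to each mapping class $\varphi$ with $\varphi(\alpha)>\alpha$ a normal form, built along an increasing path from a fixed loop $\alpha$ to $\varphi(\alpha)$. All but boundedly many of its pieces are positive. For this reason a fixed central factor suffices to pass between any two normal forms.

The following facts are standard; see \cite{SW}, \cite{HKM} for (A) and \cite{FM} for (B) and (C).

(A) The group $G$ preserves the order of loops, and $t_c(\alpha)\geq\alpha$ for all $c$ and $\alpha$. The sequence $\tau^j(\alpha)$, $j\in\mathbb Z$, is increasing and unbounded in both directions.

(B) There are finitely many $G$-orbits of simplices in $\A$. The stabilizer of a simplex is the mapping class group of the surface cut along its loops. It is finitely presented and is generated by twists about curves disjoint from these loops. We denote by $G_\alpha$ the stabilizer of $\alpha$.

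(C) The surface $S_\alpha$ obtained by cutting along $\alpha$ has two boundary circles, one on each side of $\alpha$, and its components have positive genus. Let $\lambda_\alpha$ and $\rho_\alpha$ be the twists about the left and the right circle, and put $z_\alpha=\lambda_\alpha\rho_\alpha$. By the chain relations, each twist on $S_\alpha$ occurs in a positive factorization on $S_\alpha$ of a power of $z_\alpha$. Hence, for $h\in G_\alpha$ and large $N$, the element $hz_\alpha^N$ is a product of right-handed twists on $S_\alpha$.

We say that $w$ {\it divides} $w'$ if $w'=wy$ for some $y$. By (\ref{hur}), any subsequence of the letters of a word divides it. Also, a $G$-invariant word is unchanged by cyclic permutations of its letters, because $yx_c={}^{t_c^{-1}}(x_cy)$.

If the product of a word is a power of $\tau$, then the word is central. If in addition the twists occurring in it generate $G$, then it is $G$-invariant \cite[Proposition 1.1]{KK}. Fix such a word $\Delta\in\F$, for example a product of chain factorizations of $\tau$ that involves all the Humphries curves. Each letter divides $\Delta$, so each word divides a power of $\Delta$.

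\begin{claim}\label{stable}
If $\pi(u)=\pi(v)$, then $u\Delta^k=v\Delta^k$ in $M$ for some $k$.
\end{claim}

\proof The localization $M[\Delta^{-1}]$ is a group. By (\ref{hur}), it is generated by the letters of the Humphries curves. Wajnryb's defining relations for $G$ (\cite{W}, \cite[Theorem 5.3]{FM}) are commutation and braid relations, one three-chain relation and one lantern relation, all on nonseparating curves. They hold in $M[\Delta^{-1}]$. Therefore $\pi:M[\Delta^{-1}]\to G$ is an isomorphism. \qed\\

For fixed $k$, the relation $u\Delta^k=v\Delta^k$ is a $G$-invariant congruence on $M$. It suffices to prove Theorem \ref{main}, with $\Theta$ a power of $\Delta$, for the quotient by this congruence. So, by Claim \ref{stable}, {\it we may impose on $M$ finitely many further $G$-orbits of relations that hold in $G$}. We keep the notation $M$ for the quotient.

We first use this to define letters for separating curves. For one nontrivial separating curve $c$ in each $G$-orbit, let $x_c$ be a chain word with product $t_c$. The stabilizer of $c$ is finitely generated, so we may assume that it fixes $x_c$ in $M$. Then $x_{f(c)}={}^fx_c$ is well defined. Denote by $M_\alpha$ the subsemigroup with identity generated by the $x_c$ with $c$ disjoint from $\alpha$.

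\begin{claim}\label{pump}
After imposing finitely many orbits of relations and replacing $\Delta$ by a power, we have for every loop $\alpha$:

$(i)$ every element of $M_\alpha$ divides $\Delta$;

$(ii)$ if $w,w'\in M_\alpha$ and $\pi(w)=\pi(w')$, then $wy=w'y$ for some $y\in M_\alpha$.
\end{claim}

\proof For $(i)$ we use the commutator construction of long factorizations from \cite{BKM}, \cite{BV}, \cite{DKP}. Take a chain configuration as in (\ref{sub}) and write $(x_{c_1}x_{c_2}x_{c_3})^4=x_{c_1}x_{c_3}x_{c_1}w$. Then
$$\theta=t_{d_1}t_{d_2}t_{c_1}^{-1}t_{c_3}^{-1}=t_{c_1}\pi(w).$$
Neither $d_1\cup c_1$ nor $c_3\cup d_2$ separates $S$, so there is $f\in G$ with $f(d_1)=c_3$ and $f(c_1)=d_2$. After multiplying $f$ by a power of $\tau$, we have $f=\pi(P)$ for a word $P$. Put $k=t_{d_1}t_{c_1}^{-1}$. Then $kfk^{-1}f^{-1}=\theta$, and $k$ commutes with $\theta$. Hence $f=\theta\,k^{-1}fk$, and we may impose the relation
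$$P=x_{c_1}\,w\;{}^{k^{-1}}\!P .$$
Since $k$ fixes $c_1$, iteration shows that $x_{c_1}^N$ divides $P$ for all $N$. Thus one power of $\Delta$ is divisible by all powers of all nonseparating letters.

Let $\alpha$ be nonseparating, and let $z$ be the two-letter word with product $\lambda_\alpha\rho_\alpha$. Its letters are nonseparating, and it is central in $M_\alpha$. By (C), we may impose that each letter of $M_\alpha$ divides, within $M_\alpha$, a power of $z$. Then every element of $M_\alpha$ divides a power of $z$, and hence a fixed power of $\Delta$. If $\alpha$ separates, then an element of $M_\alpha$ is a product of two words, one on each side of $\alpha$, and each side is disjoint from a nonseparating loop. This gives $(i)$.

For $(ii)$, take a finite presentation of $G_\alpha$ whose generators are twists representing all $G_\alpha$-orbits of curves in $S_\alpha$. Using Hurwitz relations, move the negative letters of each relator to the right, so that it takes the form $w_1w_2^{-1}$. Impose $w_1=w_2$. Consider the abstract semigroup on the curves of $S_\alpha$ with these relations and the Hurwitz relations. It maps onto $M_\alpha$, and its enveloping group is $G_\alpha$. By (\ref{hur}), any two of its elements have a common right multiple, and the relation ``$wy=w'y$ for some $y$'' is a congruence with cancellative quotient. By Ore's theorem, this quotient embeds in $G_\alpha$. \qed\\

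A {\it fraction} is a symbol $w/\Delta^k$ with $w\in M$ and $k\geq0$. Fractions are multiplied in the obvious way, and $\pi$, the action of $G$ and (\ref{hur}) extend to them. We say that $w/\Delta^k$ and $w'/\Delta^{k'}$ are {\it equal at level} $l\geq k,k'$ if $w\Delta^{l-k}=w'\Delta^{l-k'}$.

Equality at level $l$ is transitive. It is preserved by the action of $G$ and by multiplication by elements of $M$. Multiplication by a fraction with denominator $\Delta^k$ raises the level by $k$. We write $X\approx Y$ if $X$ and $Y$ are equal at a level bounded in terms of $g$, the fixed choices, and the parameter $n$ below, and of nothing else. Note that a chain of such equalities with a common bound has the same bound, whatever its length.

By (B), each $h\in G_\alpha$ can be written as $\pi(w)\pi(w')^{-1}$ with $w,w'\in M_\alpha$. Choose $y$ with $w'y=\Delta$ and put
$$\br h_\alpha=wy/\Delta .$$

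\begin{claim}\label{frac}
Up to $\approx$, the fraction $\br h_\alpha$ does not depend on the choices. We have
$$\br{\pi(w)}_\alpha\approx w\ \ (w\in M_\alpha),\qquad \br h_\alpha\br{h'}_\alpha\approx\br{hh'}_\alpha,\qquad {}^f\br h_\alpha\approx\br{fhf^{-1}}_{f(\alpha)} .$$
If $\alpha$ and $\beta$ are adjacent and $h\in G_\alpha\cap G_\beta$, then $\br h_\alpha\approx\br h_\beta$.
\end{claim}

\proof If $w'y=w'y'=\Delta$, then $yw'=\Delta$, and so $y\Delta=yw'y'=\Delta y'$. (A product with two overlapping invariant factors is used similarly in \cite[Claim 1]{Ku}.) Thus the choice of $y$ does not matter at level $2$. It follows that the pair $(w,w')$ may be replaced by $(wv,w'v)$ for any $v\in M_\alpha$. By such replacements, two pairs representing $h$ can be given the same second entry, and then, by Claim \ref{pump}$(ii)$, the same first entry.

In the same way, $h$ and $h'$ can be represented by pairs $(w,w')$ and $(w',w'')$. Multiplicativity then follows from $yw'=\Delta$. The other two formulas are immediate. For the last assertion, choose $w,w'\in M_\alpha\cap M_\beta$, which is possible by (B). \qed\\

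A fraction is {\it $n$-local at} $\alpha$ if it is a product of at most $n$ factors, each of the form $\br h_\beta$ or $w\in M_\beta$, where the loops $\beta$ are at distance at most $n$ from $\alpha$ in $\A$. It is {\it positive} if all factors are of the second kind. The proof of the next claim follows the derivation of a presentation from an action on a simply connected complex \cite{Br}, keeping track of levels.

\begin{claim}\label{local}
If $X$ and $Y$ are $n$-local at $\alpha$ and $\pi(X)=\pi(Y)$, then $X\approx Y$.
\end{claim}

\proof Let $B\subset\A$ be a finite subcomplex containing a simplex from each $G$-orbit. Say that $f\in G$ {\it covers} the simplices of $f(B)$. The stabilizer of a simplex acts freely, with finitely many orbits, on the set of elements covering it.

For $f,f'$ covering a vertex $\beta$ we choose a fraction $\sigma_\beta(f',f)$, with product $f'f^{-1}$ and bounded denominator, so that $\sigma_\beta(f,f)\approx1$ and
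\begin{equation}\label{eqv}
\begin{array}{rll}
\sigma_\beta(h'f',hf)&\approx\br{h'}_\beta\,\sigma_\beta(f',f)\,\br{h^{-1}}_\beta &\quad (h,h'\in G_\beta),\\[2pt]
\sigma_{k(\beta)}(kf',kf)&\approx{}^k\sigma_\beta(f',f)&\quad (k\in G).
\end{array}
\end{equation}
To do this, make a choice for finitely many representatives of $\beta$ and of the $G_\beta$-orbits of $f$ and $f'$, and extend by (\ref{eqv}). The two rules are compatible, since $\br h_\beta Z\br{h^{-1}}_\beta\approx{}^hZ$ for $Z$ with bounded denominator. We then have
\begin{equation}\label{coc}
\sigma_\beta(f'',f')\,\sigma_\beta(f',f)\approx\sigma_\beta(f'',f),\qquad
\sigma_\beta(f',f)\approx\sigma_\gamma(f',f),
\end{equation}
the latter when $f$ and $f'$ cover the edge $[\beta,\gamma]$. Indeed, (\ref{eqv}) and Claim \ref{frac} reduce (\ref{coc}) to finitely many identities, and these hold at some level by Claim \ref{stable}.

Call a pair $\mu=(\beta,f)$, where $f$ covers $\beta$, a {\it marking}. Let $\mu=(\beta_0,f)$ and $\mu'=(\beta_m,f')$ be joined by a path $\beta_0,\dots,\beta_m$ whose length is bounded in terms of $n$. Choose $f_j$ covering $[\beta_{j-1},\beta_j]$ and put
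$$\sigma(\mu',\mu)=\sigma_{\beta_m}(f',f_m)\,\sigma_{\beta_{m-1}}(f_m,f_{m-1})\cdots\sigma_{\beta_0}(f_1,f).$$
By (\ref{coc}), this does not depend on the $f_j$ up to $\approx$. It is unchanged by triangle moves and backtracks, since all the edges involved can be covered by one element. By Theorem \ref{paths}$(ii)$, it does not depend on the path. Here the number of moves is unbounded, but the lengths of the paths, and hence the levels, are bounded. Thus $\sigma$ is equivariant and $\sigma(\mu'',\mu')\sigma(\mu',\mu)\approx\sigma(\mu'',\mu)$.

Let $k\in G$ move $\alpha$ a bounded distance, and let $\mu,\mu'$ be markings at bounded distance from $\alpha$. By (\ref{hur}),
$$\sigma(k\mu',\mu')\,\sigma(\mu',\mu)\approx\sigma(k\mu',\mu)\approx{}^k\sigma(\mu',\mu)\,\sigma(k\mu,\mu)=\sigma(k\mu,\mu)\,\sigma(\mu',\mu).$$
Multiplying by $\sigma(\mu,\mu')$, we see that $[k]=\sigma(k\mu,\mu)$ does not depend on $\mu$ up to $\approx$. Therefore
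$$[kk']\approx\sigma(kk'\mu,k'\mu)\,\sigma(k'\mu,\mu)\approx[k][k'].$$
A marking at $\beta$ gives $[h]\approx\br h_\beta$ for $h\in G_\beta$. All partial products of an $n$-local fraction move $\alpha$ by at most $2n^2$. Hence $X\approx[\pi(X)]\approx Y$. \qed\\

The initial end of a loop $\alpha$ determines two corners of $S_\alpha$ at $p$, one immediately to its left and one immediately to its right. Let $L(\alpha)$ and $R(\alpha)$ be the sets of loops $a<a^{-1}$ that can be drawn in $S_\alpha$ with both ends at the left, respectively right, corner, and that do not separate their component of $S_\alpha$. Both sets are nonempty. By the classification of surfaces, $G_\alpha$ acts transitively on each of them.

\begin{claim}\label{step}
There is a constant $n_0$ with the following property. For adjacent loops $\alpha<\beta$ and any $b\in R(\beta)$, there are $a\in R(\alpha)$ and a positive fraction $P$, $n_0$-local at $\beta$, such that $\pi(P)(a)=b$.
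\end{claim}

\proof Write $a\to b$ if $a$ is carried to $b$ by a positive local fraction. The number of factors and the distances will be bounded by absolute constants in each construction.

{\it Step 1. If $a$ and $b$ are adjacent, $a<a^{-1}<b<b^{-1}$, and $a\cup b$ does not separate $S$, then $a\to b$.} Join the corner between the ends of $a$ to the corner between the ends of $b$ by a loop $c$ disjoint from both. Then
$$a<c<a^{-1}<b<c^{-1}<b^{-1}.$$
Let $\hat a$ be the closed curve parallel to $a$ on the side of the corner between its ends, and define $\hat b$, $\hat c$ likewise. Both $t_{\hat c}(a)$ and $t_{\hat a}^{-1}(c)$ are equal to the path $a$ followed by $c$. So $t_{\hat a}t_{\hat c}(a)=c$, and in the same way $t_{\hat c}t_{\hat b}(c)=b$.

{\it Step 2. If $a\in L(\gamma)$ and $b\in R(\gamma)$, then $a\to b$.} Since $g\geq3$, there are disjoint $a_0\in L(\gamma)$ and $b_0\in R(\gamma)$ running over different handles of $S_\gamma$. Write $a=f(a_0)$ and $b=f'(b_0)$ with $f,f'\in G_\gamma$. By (C), for large $N$ both $z_\gamma^Nf^{-1}$ and $f'z_\gamma^N$ belong to $\pi(M_\gamma)$. The twist $\lambda_\gamma$ fixes $b_0$, and $\rho_\gamma$ fixes $a_0$. Hence, with $k=\lambda_\gamma^N\rho_\gamma^{-N}$, Step 1 gives
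$$a\to z_\gamma^N(a_0)=k(a_0)\to k(b_0)=z_\gamma^{-N}(b_0)\to b .$$

{\it Step 3.} By inserting $\alpha^{-1}$ or $\beta^{-1}$ and working backwards, we may assume that no end of $\alpha$ or $\beta$ lies between their initial ends. Cut $S$ along $\alpha\cup\beta$, and let $U$ be the component containing the corner between the initial ends. If $U$ has positive genus, then a loop from this corner over a handle of $U$ belongs to $R(\alpha)\cap L(\beta)$, and Step 2 applies. This covers the case $\beta=\alpha^{-1}$ and the case in which the ends of $\alpha$ and $\beta$ alternate.

Suppose that $U$ is planar. The cut surface has three boundary circles: $C_1$ along the left side of $\alpha$, $C_2$ along the right side of $\beta$, and $C_0\subset U$ along the remaining two sides. Since $g\geq3$, the component $U$ does not contain all three.

If $C_2$ lies in a component $U'\neq U$, then the component of $S_\beta$ on the right of $\beta$ is either $U'$, or $U'$ with the disc $U$ attached along $\alpha$. In both cases $b$ can be drawn in $U'$ and does not separate it. So $b\in R(\alpha)$, and we take $a=b$.

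Otherwise $U$ is an annulus bounded by $C_0$ and $C_2$. Then $\alpha$ separates $S$ into a part of genus one on its right and a part of genus $g-1$ on its left. Let $a$ be the loop from our corner that runs in $U$ parallel to $C_0$. Then $a\in R(\alpha)$. In the surface cut along $a\cup\beta$, the component containing the corner between $a^{-1}$ and $\beta$ contains the whole left part. A loop $a'$ from that corner over a handle of the left part belongs to $L(\beta)$. By Steps 1 and 2, $a\to a'\to b$. \qed\\

Fix a loop $\alpha$ and a loop $e\in R(\alpha)$. Let $\varphi\in G$ satisfy $\varphi(\alpha)>\alpha$. A {\it transport} for $\varphi$ consists of the following data:
\begin{itemize}
\item an increasing edge path $\alpha=\alpha_0<\dots<\alpha_m=\varphi(\alpha)$;
\item loops $e_j\in R(\alpha_j)$ with $e_m=\varphi(e)$;
\item fractions $P_j$, called {\it steps}, such that $P_j$ is $(n_0+1)$-local at $\alpha_j$, $\pi(P_j)(e_{j-1})=e_j$, and at most one step is not positive.
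\end{itemize}
By Claim \ref{step}, applied from $j=m$ downwards, each increasing path carries a transport whose steps are all positive and $n_0$-local. Moreover, {\it any} two loops $e_{j-1}\in R(\alpha_{j-1})$ and $e_j\in R(\alpha_j)$ can be joined by a possibly nonpositive step $P\br h_{\alpha_{j-1}}$.

The element $\pi(P_m\cdots P_1)^{-1}\varphi$ takes $e$ to $e_0$. So it equals $rh$, where $h\in G_\alpha$, $h(e)=e_0$, and $r\in G_{e_0}$. The {\it value} of the transport is
\begin{equation}\label{val}
P_m\cdots P_1\,\br r_{e_0}\br h_\alpha .
\end{equation}
It has product $\varphi$ and bounded denominator. We call $\br r_{e_0}\br h_\alpha$ its {\it tail}.

\begin{claim}\label{indep}
The values of any two transports for $\varphi$ are equal at a level independent of $\varphi$ and of the transports.
\end{claim}

\proof Suppose first that the transports coincide outside a stretch of at most two steps. If the stretch begins at $\alpha_0$, where we allow $e_0$ to change, apply Claim \ref{local} to the stretch together with the tail. If it begins at a common loop $e_j$, let $Q$ and $Q'$ be the two products of steps over it. By Claim \ref{local}, $Q'\approx Q\br k_{e_j}$ for some $k\in G_{e_j}$. Put $P=P_j\cdots P_1$. By (\ref{hur}) and Claim \ref{frac},
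$$\br k_{e_j}P\approx P\br{k'}_{e_0},\qquad k'=\pi(P)^{-1}k\,\pi(P).$$
A second application of Claim \ref{local} absorbs $\br{k'}_{e_0}$ into the tail. The other factors of (\ref{val}) have bounded total denominator, so the level is bounded. From now on we use only modifications of this kind.

Let $T$ be a transport whose steps other than $P_j$ are positive. Let $T^+$ be any transport with positive steps, along the same path, that agrees with $T$ from $e_j$ upwards. One exists by Claim \ref{step}. If $j>1$, replace $P_j$ by $P_j^+$, and replace $P_{j-1}$ by a step from $e_{j-2}$ to $e^+_{j-1}$. This moves the exceptional step down by one. Repeat, and finally replace the first step by $P_1^+$. Thus the values of $T$ and $T^+$ agree. The case $j=m$ shows that all positive transports along one path have the same value.

Next let two paths differ by a triangle move. Take a positive transport along the longer path, and replace the two steps in question by a single step. By the above, its value agrees with that of a positive transport along the shorter path. Theorem \ref{paths}$(i)$ completes the proof. \qed\\

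Denote by $N(\varphi)$ the value of a transport for $\varphi$.

\begin{claim}\label{mult}
If $\varphi(\alpha)>\tau(\alpha)$, then $x_cN(\varphi)\approx N(t_c\varphi)$ for every nonseparating curve $c$.
\end{claim}

\proof The curve $c$ is disjoint from some loop, and hence from all images of that loop under powers of $\tau$. By (A), one of these images, $\gamma$, satisfies $\alpha<\gamma\leq\tau(\alpha)$. Take an increasing path from $\alpha$ to $\varphi(\alpha)$ with $\alpha_j=\gamma$, and a transport along it with positive $n_0$-local steps. Put $t=t_c$. Then
$$x_c\,P_m\cdots P_1={}^tP_m\cdots{}^tP_{j+1}\,(x_cP_j)\,P_{j-1}\cdots P_1 .$$
Since $t(\gamma)=\gamma$ and $x_c\in M_\gamma$, the factors on the right are the steps of a transport for $t\varphi$ along the increasing path $\alpha_0,\dots,\alpha_j,t(\alpha_{j+1}),\dots,t(\alpha_m)$. Its tail is unchanged. Now apply Claim \ref{indep}. \qed\\

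By (A), we have $\pi(u)\tau^2(\alpha)>\tau(\alpha)$ for all $u\in\F$. Multiplication by a letter does not raise the level. So Claim \ref{mult} and induction on the length of $u$ give
$$u\,N(\tau^2)\approx N(\pi(u)\tau^2)$$
at one level $l$ for all $u$. Write $N(\tau^2)=y/\Delta^k$. If $\pi(u)=\pi(v)$, then $uy\Delta^{l-k}=vy\Delta^{l-k}$. The word $y\Delta^{l-k}$ does not depend on $u$ and $v$, and it divides a power of $\Delta$. This proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{hurw}}

In this section equalities of words are taken in $\F$. The plan is to compensate each substitution by the opposite substitution in an auxiliary word.

Let $l_j=r_j$, $1\leq j\leq J$, represent the $G$-orbits of relations (\ref{sub}). Choose a power $D_0$ of $\Delta$ and words $y_j$ divisible by $\Delta$ such that $l_jy_j=D_0$. The words $D_j=r_jy_j$ are central and $G$-invariant. Therefore $D_j=y_jr_j$ and $l_jD_j=r_jD_0$. Consequently, if $w'$ is obtained from $w$ by replacing a subword ${}^fl_j$ by ${}^fr_j$, then
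\begin{equation}\label{exch}
wD_j=w'D_0 .
\end{equation}
For a large $N$ and $a\in\mathbb Z^J$ with all $|a_j|\leq N$, put
$$Z(a)=\prod_{j=1}^J l_j^{\,N-a_j}r_j^{\,N+a_j}.$$
Let $\varepsilon_j$ be the $j$th basis vector. By (\ref{exch}), $Z(a)D_j=Z(a+\varepsilon_j)D_0$. Hence, for $w$ and $w'$ as above,
\begin{equation}\label{store}
w\,Z(a+\varepsilon_j)\,D_0=w'\,Z(a)\,D_0 .
\end{equation}

Let $\Lambda\subset\mathbb Z^J$ be the lattice of vectors $\nu$ such that $\prod_j(D_jD_0^{-1})^{\nu_j}=1$ in the group $\F[\Delta^{-1}]$. Fix a basis of $\Lambda$. Write each basis vector as $\nu=\nu^+-\nu^-$ with nonnegative $\nu^\pm$, and let $|\nu^\pm|$ be the sum of the coordinates. There is $q\geq1$, depending only on $g$, such that for all basis vectors
$$D_0^{\,q-|\nu^+|}\prod_jD_j^{\nu_j^+}=D_0^{\,q-|\nu^-|}\prod_jD_j^{\nu_j^-}.$$
Multiplying by $Z(a-\nu^-)$, we get
\begin{equation}\label{latt}
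Z(a+\nu)D_0^q=Z(a)D_0^q ,
\end{equation}
provided $N$ is large enough for the words involved to be defined.

Now let $us_0=vs_0$. By Theorem \ref{main}, the word $u\Theta$ is transformed into $v\Theta$ by Hurwitz moves and substitutions. Let $m_j$ be the number of substitutions $l_j\to r_j$ minus the number of substitutions $r_j\to l_j$. Since $u=v$ in $\F[\Delta^{-1}]$, equation (\ref{exch}) shows that $m\in\Lambda$. For $N$ sufficiently large, repeated use of (\ref{store}) and then of (\ref{latt}) gives
$$u\,\Theta\,Z(0)D_0^q=v\,\Theta\,Z(-m)D_0^q=v\,\Theta\,Z(0)D_0^q .$$

Each $\pi(l_j)$ is a product of at most four commuting nonseparating twists. Hence $\pi(Z(0))$ is a product of at most $4J$ powers of such twists. By Claim \ref{pump}$(i)$, there is $y\in\F$ with $\pi(Z(0)y)=\pi(\Delta)^{4J}$. The word $s=\Theta Z(0)D_0^qy$ satisfies $us=vs$, and its product is a power of $\tau$ independent of $u$, $v$ and $N$. \qed

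\section{Proof of Theorem \ref{neg}}

Since $h+b\geq4$, the surface $\Sigma$ is obtained from a four-holed sphere $\Sigma_0$ by attaching one-handles. Right-handed twists move every properly embedded arc weakly to the right \cite{HKM}. So if a product of them fixes an arc, then each factor fixes it. Applying this to the cocores of the handles, we see that a positive factorization of a mapping class supported in $\Sigma_0$ involves only curves in $\Sigma_0$.

The mapping class group of $\Sigma_0$ embeds in that of $\Sigma$ and equals $\mathbb Z^4\times F$. Here $\mathbb Z^4$ is generated by the boundary twists, and $F$ is freely generated by two interior twists $x,y$ of a lantern. Every other interior twist is conjugate to $x$, to $y$, or to the third twist of the lantern, whose projection to $\mathbb Z^4$ is $(1,1,1,1)$. Hence positive factorizations of elements of $F$ consist of conjugates of $x$ and $y$ in $F$.

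Consider
$$w=x^{-L}y^Lx^Ly^{-L}x^Ly^L .$$
By abelianization, each positive factorization of $w$ has length $2L$. Two of them are
$$u=(x^{-L}yx^L)^L\,(y^{-L}xy^L)^L,\qquad v=(x^{-L}y^Lxy^{-L}x^L)^L\,y^L .$$
The word $w$ is modelled on Milnor's curve bounding two different immersed discs, and we count its factorizations by Blank's method (see \cite{Po}).

\begin{claim}\label{two}
The element $w$ has at most two Hurwitz classes of positive factorizations.
\end{claim}

\proof A factorization defines a map from a disc with $2L$ holes to the wedge of two circles. The outer boundary spells $w$, and each inner boundary spells $x$ or $y$. Make the map transverse to the midpoints of the two circles, and consider their preimage.

By coorientation, each hole is joined by an arc to a positive letter of $w$. Therefore closed components of the preimage enclose no holes, and they can be removed by a homotopy. The remaining arcs pair each negative letter of $w$ with a positive letter of the same name, without crossings. This pairing determines the system of arcs up to a homeomorphism of the holed disc. The arcs cut the surface into discs, so the pairing determines the Hurwitz class.

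Number the six syllables of $w$ from left to right. An arc joining syllables $1$ and $3$ would cross one joining $2$ and $4$. An arc joining $1$ and $5$ would cross one joining $4$ and $6$. So either syllable $1$ is paired entirely with $3$ and $4$ with $6$, or $1$ is paired entirely with $5$ and $4$ with $2$. Each case gives a single noncrossing pairing. \qed\\

Let $F_u$ and $F_v$ be the subgroups generated by the factors of $u$ and of $v$. They are invariant under Hurwitz moves. The Stallings graph of $F_u$ consists of two segments labelled $x^{-L}$ and $y^{-L}$ issuing from the base point, with a $y$-loop and an $x$-loop at their respective ends. The graph of $F_v$ consists of a $y$-loop at the base point and a segment labelled $x^{-L}y^L$ with an $x$-loop at its end.

Read $w$ in both graphs simultaneously. At each stage, the two current vertices have exactly two outgoing labels in common: the next letter of the cyclic word $w$ and the inverse of the previous one. Thus the base component of the fibre product of the graphs is a circle labelled $w$, and $F_u\cap F_v$ is generated by $w$. By abelianization, this group contains no conjugate of $x$ or $y$. So no twist occurs both in the class of $u$ and in the class of $v$. In particular these classes are distinct, and by Claim \ref{two} there are no others. \qed

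\end{document}
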